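# Local uniformization of foliations in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local uniformization for algebraic foliations in characteristic zero, with no restriction on the dimension, the rank of the foliation, or the valuation. Along any valuation, a foliation has a birational orbifold model on which it is locally free and has no nilpotent singular generator, and on which any given functions are monomials. In particular, every foliation has a log canonical model along every valuation.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic zero and $K/k$ a finitely generated field. A *foliation* is a $K$-subspace $\mathcal F\subset\operatorname{Der}_kK$ closed under the bracket.

Zariski [Za] proved that functions can be monomialized along any valuation of $K$. Decaup [De] gave a simultaneous version, using key polynomials and the Puiseux packages of Cano, Roche and Spivakovsky [CRS]. Those packages were introduced for the corresponding problem for foliations, where the following is known.

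* In dimension two, reduction of singularities is due to Seidenberg [Se].
* In dimension three, it is due to Cano [Ca] in codimension one, and to Panazzolo [Pa] and McQuillan–Panazzolo [MP] for vector fields. The valuative approach is carried out in [CRS].
* In arbitrary dimension, Fernández-Duque [FD] and Cano–Fernández-Duque [CF] treat foliations of codimension one, along valuations of rank one with residue field $k$.
* Foliations with a full set of algebraic or Darboux first integrals are treated in [AK, Cu, Be, ABTW].

For general foliations, including vector fields, reduction of singularities has been open from dimension four on; see the survey [CS, §2]. We solve the local problem in general.

An *orbifold germ* is a pair $(A,K')$ with the following properties. The ring $A$ is a normal local $k$-algebra, essentially of finite type, with fraction field $K$. The extension $K'/K$ is finite abelian, and the normalization $B$ of $A$ in $K'$ is regular. The *cover* $(R,\mathfrak m)$ is a strict henselization of $B$ at a maximal ideal. Thus $A$ has an abelian quotient singularity.

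A *boundary* is a part $\pi_1,\dots,\pi_p$ of a regular system of parameters of $R$, consisting of $\operatorname{Gal}(K'/K)$-eigenvectors in $B$. Put
$$\mathcal E=\{\partial\in\mathcal F\otimes_K\operatorname{Frac}R:\ \partial R\subset R,\ \ \partial\pi_i\in\pi_iR\}.$$
We call $\mathcal F$ *elementary* on the germ if $\mathcal E$ is free and every $\partial\in\mathcal E\setminus\mathfrak m\mathcal E$ either is nonsingular ($\partial R\not\subset\mathfrak m$) or acts non-nilpotently on $\mathfrak m/\mathfrak m^2$.

**Theorem A.** *Let $\mathcal F$ be any foliation of $K$, let $O\supset k$ be any valuation ring of $K$, and let $f_1,\dots,f_n\in O$ be nonzero. There is an orbifold germ $(A,K')$ with boundary such that $O$ dominates $A$, the foliation $\mathcal F$ is elementary, and each $f_i$ is a unit of $R$ times a monomial in the boundary.*

**Corollary B.** *For every projective model $X$ of $K$, there is a projective birational morphism $Y\to X$ such that, at the center of $O$, the variety $Y$ has an abelian quotient singularity and $\mathcal F$ is log canonical.*

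Orbifold points are already needed for vector fields in dimension three, by an example of Sanz and Sancho (see [MP]). We do not claim a global resolution, a factorization into blow-ups with smooth centers, or any result in positive characteristic.

The main new step is Theorem 2.4. It says that, on a completed valued field, a derivation that does not attain its norm equals $\partial/\partial u$ in suitable coordinates. The proof studies a finite-dimensional Lie algebra of leading terms of derivations, in place of a decreasing resolution invariant. Section 4 treats the directions normal to the center of the valuation, and §§5–6 produce algebraic models. The use of towers of immediate extensions follows Temkin [Te] and Kedlaya [Ke].

Besides standard commutative algebra and Lie theory, we use three facts.

* **(O)** (Ostrowski) A henselian valued field of residue characteristic zero is defectless. So it is algebraically closed if its residue field is algebraically closed and its value group is divisible. Also, finite extensions of a complete such field have orthogonal bases.
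* **(P)** (Perron, Zariski [Za]) In a finitely generated subgroup of $\mathbb R$, finitely many nonnegative elements lie in the monoid generated by some basis of positive elements.
* **(L)** Over an algebraically closed field of characteristic zero, a Lie algebra of matrices without nonzero nilpotent elements is abelian. This follows from the theorems of Levi and Lie.

## 2. Straightening derivations

A *c-field* is an algebraically closed field $C\supset k$ with a dense subfield of finite transcendence degree, complete for a nontrivial absolute value that is trivial on $k$. Write $C^\circ$, $C^{\circ\circ}$, $\widetilde C$ and $\Gamma$ for its valuation ring, maximal ideal, residue field and value group. For $\Sigma\subset C$, let $\langle\Sigma\rangle$ be the smallest closed, algebraically closed subfield containing $k(\Sigma)$.

Let $T(C)$ be the space of $k$-derivations of $C$ with finite norm
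$$\|\partial\|=\sup_{f\ne0}|\partial f|/|f|.$$
Write $\partial'\equiv\partial$ if $\|\partial'-\partial\|<\|\partial\|$. Call $\partial\neq0$ *contracting* if $|\partial f|<\|\partial\|\,|f|$ for all $f\ne0$.

A *frame* is a tuple $t=(\xi,x)$, where $\xi$ lifts a transcendence basis of $\widetilde C/k$ and the $|x_i|$ form a $\mathbb Q$-basis of $\Gamma$. Fix compatible roots of the $x_i$. The elements $x^\gamma$ with rational exponents are the *monomials*. By (O), their span over $\overline{k(\xi)}$ is dense in $\langle t\rangle$. So the $t_i\partial/\partial t_i$ form an orthonormal basis of $T(\langle t\rangle)$.

Every nonzero $f\in C$ has the form $cx^\gamma(1+\epsilon)$ with $c\in\overline{k(\xi)}$ and $|\epsilon|<1$. Hence
$$\|\eta\|\le s\ \text{ and }\ \max_i|\eta t_i/t_i|<s\quad\Longrightarrow\quad|\eta f|<s|f|\ \text{ for all }f\ne0.\tag{2.1}$$

**Lemma 2.1.** *Let $C=\langle L,u\rangle$ be an immediate extension of c-fields, with $\rho=\operatorname{dist}(u,L)>0$.*

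*(a) $L[u]$ is dense in $C$. If $0\ne f\in L[u]$, and $a\in L$ has $|u-a|$ close enough to $\rho$, then $f=\sum f_n(u-a)^n$ with $|f_n(u-a)^n|<|f_0|$ for $n\ge1$.*

*(b) $\partial_u$ extends to a contracting derivation of norm $1/\rho$, and $\rho^n|\partial_u^nf|\to0$ for all $f\in C$.*

*(c) For $r>1$, every $g\in C$ equals $\partial_uh$ for some $h$ with $|h|\le r\rho|g|$. Moreover, $\operatorname{dist}(f,L)=\rho|\partial_uf|$.*

*(d) For $a\in L$, each $\eta\in T(L)$ has an extension that kills $u-a$ and has norm at most $\|\eta\|\,|u-a|/\rho$.*

*Proof.* Since $C/L$ is immediate, $|u-b|>\rho$ for all $b\in L$. If $|u-a|<|u-b|$, then
$$u-b=(a-b)\Big(1+\frac{u-a}{a-b}\Big),$$
and the fraction has absolute value less than $1$. Factoring $f$ gives the expansion in (a). It also shows that the closure of $L[u]$ is a field, and this field is $C$ by (O).

The bounds in (b) and (d) are checked on linear factors and extend by density. The limit in (b) is clear for polynomials and also extends by density.

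For (c), integrate the expansion in (a) term by term, and write a general $g$ as a convergent sum of polynomials. This gives $\operatorname{dist}(f,L)\le\rho|\partial_uf|$ for polynomials, hence for all $f$. The opposite inequality follows from (b). ∎

Call a derivation *straight* if it equals $\partial_u$ for some such presentation of $C$.

A *tower* is a tuple $w=(t,u_1,\dots,u_e)$ with $t$ a frame, $u_j\notin\langle t,u_{<j}\rangle$ and $C=\langle w\rangle$. By Lemma 2.1, the commuting derivations $\partial/\partial w_i$ form a basis of $T(C)$. Given $r>1$, we may translate each $u_j$ by an element of $\langle t,u_{<j}\rangle$ so that all $\|w_i\partial/\partial w_i\|\le r$. Then
$$\|\eta\|\le r\max_i|\eta w_i/w_i|\quad\text{for all }\eta\in T(C).\tag{2.2}$$
Partial towers can be completed, so their length is at most $\dim T(C)$. Hence a closed, algebraically closed subfield over which $C$ is immediate is again a c-field.

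Let $C=\langle L,u_1,\dots,u_c\rangle$ be immediate over $L$. Call $u$ a *layer* over $L$ if there are numbers $\rho_i>0$ and $L$-derivations $\partial_i\in T(C)$ with $\partial_iu_j=\delta_{ij}$ and
$$\operatorname{dist}(f,L)=\max_i\rho_i|\partial_if|\quad\text{for all }f\in C.\tag{2.3}$$
Then $\|\partial_i\|=1/\rho_i$. The distance from $u_i$ to $L$ is $\rho_i$, and so is its distance to $\langle L,u_j:j\ne i\rangle$. By Lemma 2.1(c), a single element is always a layer.

**Lemma 2.2.** *Let $u$ be a layer over $L$ and $\eta\in T(C)$.*

*(a) If $\rho_i\|[\partial_i,\eta]\|<s$ for all $i$, then $\|\eta-\eta_0\|<s$ for some $\eta_0$ commuting with all $\partial_i$. Any such $\eta_0$ maps $L$ and the $u_i$ into $L$.*

*(b) If $\eta L\subset L$ and $\|\eta|_L\|<s$, then $\eta$ is at distance less than $s$ from $\sum C\partial_i$.*

*Proof.* (a) Take a tower of $L$ followed by $L$-translates of the $u_i$, satisfying (2.2) with $r$ close to $1$. We have $\partial_i\eta w_j=[\partial_i,\eta]w_j$. By (2.3), we can therefore choose $\eta_0w_j\in L$ with $|\eta w_j-\eta_0w_j|<s|w_j|/r$. The last assertion also follows from (2.3).

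(b) Subtract an extension of $\eta|_L$ given by Lemma 2.1(d). ∎

**Lemma 2.3.** *If $\partial$ is straight and $\partial'\equiv\partial$, then $\partial'$ is straight. Nonzero $C$-multiples of $\partial$ are straight.*

*Proof.* Write $\partial=\partial_u$ and choose $r>1$, $\theta<1$ with $r\rho\|\partial-\partial'\|\le\theta$. By successive approximation, the first assertion of Lemma 2.1(c) holds for $\partial'$ with this $r$. So for each $f$ there is $f'$ with
$$\partial'f'=\partial f,\qquad|f'-f|\le\theta|f|.$$
The field $L'=\ker\partial'$ is closed and algebraically closed. It contains $f'$ for each $f\in L$, so $C/L'$ is immediate.

For $f=\sum f_n(u-a)^n$ as in Lemma 2.1(a), the element $\sum f_n'((u-a)')^n$ lies in $L'[u']$ and is within $\theta|f|$ of $f$. Thus $L'[u']$ is dense and $\partial'=\partial_{u'}$. Finally, for $g\neq0$ we have $g\partial\equiv c\partial=\partial_{u/c}$ for some $c\in L$. ∎

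For $s>0$ put
$$\mathfrak n_s=\{\partial:|\partial f|<s|f|\text{ for all }f\ne0\}\,/\,\{\partial:\|\partial\|<s\}.$$
Multiplication by $c\in C^\times$ identifies $\mathfrak n_s$ with $\mathfrak n_{|c|s}$. Choose a complement $\Delta$ of $\Gamma$ in the $\mathbb Q$-vector space $\mathbb R_{>0}$, and put $\mathfrak n=\bigoplus_{s\in\Delta}\mathfrak n_s$.

The bracket makes $\mathfrak n$ a graded Lie algebra over $\widetilde C$; it is $\widetilde C$-bilinear because of the strict inequality in the definition. Lifts of a homogeneous basis are orthogonal, so $\dim\mathfrak n\le\dim T(C)$.

**Theorem 2.4.** *Every contracting derivation of a c-field is straight, and $\mathfrak n$ is nilpotent.*

*Proof.* We use induction on $\dim T(C)$. By Lemma 2.3, straightness is a property of nonzero homogeneous elements of $\mathfrak n$.

First, a straight element is ad-nilpotent. Indeed, in a tower ending with $u$, the derivation $(\operatorname{ad}\partial_u)^n\eta$ sends $w_j$ to $\partial_u^n(\eta w_j)$, and Lemma 2.1(b) applies.

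*Claim. Let $\varepsilon$ be straight and $\partial\ne0$ homogeneous, with $[\varepsilon,\partial]\in\widetilde C\varepsilon$. Then $\partial$ is straight and $[\varepsilon,\partial]=0$.*

Represent $\varepsilon$ by $\partial_u$, where $C=\langle L,u\rangle$. Represent the bracket by $\lambda\partial_u$, where $\lambda\in L$ and either $\lambda=0$ or $|\lambda|=\|\partial\|$. Apply Lemma 2.2(a) to $\partial-\lambda u\partial_u$. We obtain a representative of $\partial$ with
$$\partial L\subset L,\qquad\partial u=\lambda u+b,\quad b\in L.$$
Let $\delta=\partial|_L$. If $\|\delta\|<\|\partial\|$, then $\partial\equiv g\partial_u$ by Lemma 2.2(b), and the claim holds. Otherwise $\delta$ is contracting. By induction, $L=\langle L_0,v\rangle$ and $\delta=\partial_v$.

The equation $\delta a-\lambda a=b$ has a solution $a\in L$. For $\lambda=0$ this is Lemma 2.1(c). For $\lambda\ne0$, choose $\lambda_0\in L_0$ with $|\lambda-\lambda_0|<|\lambda|$. The series $\sum\lambda_0^{-n-1}\delta^n$ converges pointwise to an inverse of $\lambda_0-\delta$, of norm at most $1/|\lambda|$. So $\lambda-\delta$ is invertible too.

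Now $\partial(u-a)=\lambda(u-a)$. Since $\partial$ is contracting, $\lambda=0$. Thus $\partial$ is $\partial_v$ over $\langle L_0,u-a\rangle$, which proves the claim.

Suppose $\mathfrak n\ne0$. Then $C\ne\langle t\rangle$, so the last variable of a tower gives a straight element $\varepsilon$. If $\mathfrak n$ were semisimple, the Jacobson–Morozov theorem would give $h$ with $[h,\varepsilon]=2\varepsilon$. The component of $h$ in $\mathfrak n_1$ would then contradict the claim.

So the radical of $\mathfrak n$ is nonzero. Its last nonzero derived term $\mathfrak a$ is an abelian ideal, and is graded because it is stable under all automorphisms. The nilpotent operator $\operatorname{ad}\varepsilon$ kills a nonzero homogeneous element of $\mathfrak a$, which is straight by the claim. By the claim again, all nonzero homogeneous elements of $\mathfrak a$ are straight.

Every homogeneous $\partial\neq0$ has a homogeneous eigenvector in $\mathfrak a$. This is clear if its degree is $1$. Otherwise $\operatorname{ad}\partial$ is nilpotent, since $\Delta$ is torsion-free. A third use of the claim shows that $\partial$ is straight.

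Finally, the homogeneous elements are ad-nilpotent and form a set closed under the bracket. By Jacobson's form of Engel's theorem, $\mathfrak n$ is nilpotent. ∎

## 3. Invariant coordinates

Let a profinite group $G$ act continuously on $C$ by isometric $k$-automorphisms, with kernel $\mu$. Actions on finite-dimensional $C$-spaces are assumed continuous and semilinear, and such spaces carry invariant norms. Nonzero rational numbers have absolute value $1$, so Riemann sums over $G$ converge. This gives an averaging projection $\operatorname{Av}$ of norm at most $1$ onto the invariants.

Averaging over small open subgroups shows that the elements with finite orbit form a dense subfield of $C$. This subfield is Galois over $C^G$ with group $G/\mu$. In particular, invariant frames exist.

If $C$ is immediate over a $G$-stable subfield $L$, then the kernel of the action on $L$ is still $\mu$. Indeed, the average over that kernel satisfies $|\operatorname{Av}f-f|<|f|$ for all $f\neq0$. Applied to $f-\operatorname{Av}f$, this forces $f=\operatorname{Av}f$.

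If an invariant derivation is straight, then its kernel is $G$-stable, and averaging makes $u$ invariant.

**Lemma 3.1.** *Let $m\ne0$ be a vector fixed by $\mu$. There are $b_i,c_i\in C$ with $|b_ic_i|\le1$ and $\|m-\sum c_i\operatorname{Av}(b_im)\|<\|m\|$.*

*Proof.* After a small change, $m$ is fixed by an open normal subgroup $U\supset\mu$. Let $(b_i)$ be an orthogonal basis of $C^U/C^G$, and let $(c_i)$ be the dual basis for the pairing $\operatorname{Av}(bc)$. Then $m=\sum c_i\operatorname{Av}(b_im)$. The coefficient of $b_i$ in $c_i^{-1}$ is $1$, so $|b_ic_i|\le1$. ∎

Call a layer $u$ of $C$ over $L$ *affine* if all ratios $\rho_i/\rho_j$ lie in $\Gamma$, and every $\eta\in T(C)$ with $\|\eta\|\le1$ is at distance less than $1$ from some $\eta_0$ satisfying
$$\eta_0L\subset L,\qquad\eta_0u=Qu+b,$$
where the matrix $Q$ and the vector $b$ have entries in $L$.

**Proposition 3.2.** *$C$ has an invariant tower consisting of a frame followed by successive affine layers.*

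*Proof.* By induction on $\dim T(C)$, it suffices to construct the top layer when $C\ne\langle t\rangle$. Then $\mathfrak n\ne0$, so by Theorem 2.4 its center has a nonzero homogeneous component $\mathfrak z$. The lifts of elements of $\mathfrak z$ form an open $G$-stable $C^\circ$-module, which is preserved by averaging. By Lemma 3.1, $\mathfrak z$ has a basis represented by multiples of invariant derivations $\varepsilon_1,\dots,\varepsilon_c$. These derivations are orthogonal.

We construct an invariant layer with $\partial_i\equiv\varepsilon_i$, one variable at a time. Suppose that $u_1,\dots,u_{j-1}$ has been constructed over a $G$-stable field $L$. By Lemma 2.2(a) and averaging, we may assume that $\varepsilon_j$ commutes with the earlier $\partial_i$. By orthogonality and Lemma 2.2(b), $\|\varepsilon_j|_L\|=\|\varepsilon_j\|$.

Theorem 2.4 now gives $L=\langle L_0,u_j\rangle$ with $\varepsilon_j|_L=\partial_{u_j}$ and $u_j$ invariant. From each earlier $u_i$, subtract an invariant primitive in $L$ of $\varepsilon_ju_i$. Then $\varepsilon_ju_i=0$ for $i<j$. Formula (2.3) for the enlarged tuple follows by approximating $f$ first in $L$ and then in $L_0$.

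Let $u$ be the resulting layer and $L$ its base field. If $\|\eta\|\le1$, then $\operatorname{ad}\eta$ is a derivation of the Lie ring $\mathfrak n$, so it preserves $\mathfrak z$. Hence there are $Q_{ji}\in L$ with
$$\rho_i\Big\|[\partial_i,\eta]-\sum_jQ_{ji}\partial_j\Big\|<1.$$
Apply Lemma 2.2(a) to $\eta-\sum Q_{ji}u_i\partial_j$. ∎

**Lemma 3.3.** *Let $w$ be a tower, and suppose $|w_i'-w_i|\,\|\partial/\partial w_i\|\le\theta<1$ for all $i$. There is an isometric automorphism $\tau$ of $C$ with $\tau w=w'$ and $|\tau f-f|\le\theta|f|$. Moreover, $\|\tau\eta\tau^{-1}-\eta\|\le\theta\|\eta\|$.*

*Proof.* Take $\tau f=\sum_\beta(\partial_w^\beta f)(w'-w)^\beta/\beta!$. It is a ring homomorphism, and $\tau-1$ has operator norm at most $\theta$. ∎

## 4. Linear systems

A *linear system* over $C$ consists of a finite-dimensional space $M$ and a finite-dimensional $C$-space $\mathcal G$ of pairs $D=(\partial_D,\nabla_D)$. Here $\partial_D\in T(C)$, and $\nabla_D$ is an additive operator on $M$ satisfying the Leibniz rule over $\partial_D$. We require that:

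* $\mathcal G$ is closed under commutators;
* $G$ acts on $M$ and preserves $\mathcal G$;
* no nonzero $D$ with $\partial_D=0$ acts nilpotently on $M$.

We write $Df$ and $Dm$ for the two actions.

**Theorem 4.1.** *There exist a $G$-stable c-field $L$ with $C/L$ immediate, invariant elements $(v_j)$ extending any tower of $L$ to a tower of $C$, a $G$-stable $L$-form $M_0$ of $M$, a $G$-stable free $L^\circ$-lattice $\Lambda\subset M_0$, and a basis $(D_j,\theta_i)$ of $\mathcal G$, with these properties.*

*(1) $D_j$ kills $L$ and $M_0$, and $D_jv_l=\delta_{jl}$.*

*(2) $\theta_i$ kills the $v_j$, preserves $L$ and $\Lambda$, and has norm at most $1$ on $L$.*

*(3) Let $t$ be a frame of $L$. Consider the combinations $\theta=\sum g_i\theta_i$ with $g_i\in L^\circ$ and all $|\theta t_l/t_l|<1$. They act on $\Lambda/L^{\circ\circ}\Lambda$ by commuting linear maps, and $\theta$ acts non-nilpotently if some $|g_i|=1$.*

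Write $M=\bigoplus M_\nu$ as a sum of indecomposable $\mathcal G$-modules, and fix bases. Let $\alpha_\nu(D)$ be the trace of the matrix of $D$ on $M_\nu$, divided by $\dim M_\nu$. By the Krull–Schmidt theorem, the forms $\alpha_\nu$ are unique up to order and up to adding rational multiples of forms $dg/g$.

The forms $\alpha_\nu$ and $df$ are *closed*, meaning that $\omega([D,D'])=D\omega(D')-D'\omega(D)$. A basis of $\mathcal G$ dual to a basis of closed forms is commuting.

The ideal $\mathfrak k=\{D:\partial_D=0\}$ is abelian by (L). Each $[\nabla_D,\cdot]$ is a derivation of the commutative algebra generated by $\mathfrak k$, so it kills the idempotents of that algebra. Therefore $D\in\mathfrak k$ has the single eigenvalue $\alpha_\nu(D)$ on $M_\nu$, and
$$\partial_D=0\ \text{ and all }\alpha_\nu(D)=0\quad\Longrightarrow\quad D=0.\tag{4.1}$$

The next lemma is a variant of the decomposition theorems of Robba and Christol–Dwork; compare [Ke].

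**Lemma 4.2.** *Let $D$ belong to a commuting basis of $\mathcal G$. Put $\partial=\partial_D$ and $\nabla=\nabla_D-\alpha_\nu(D)$ on $M_\nu$.*

*(a) Each $m\in M_\nu$ satisfies a relation $\nabla^nm=\sum_{i<n}a_i\nabla^im$ with $|a_i|\le\|\partial\|^{n-i}$.*

*(b) If $\partial$ is straight, then in some basis all entries of the matrix of $\nabla$ have absolute value less than $\|\partial\|$.*

*Proof.* Filter $M_\nu$ by $\nabla$-stable subspaces with cyclic quotients, the first generated by $m$. Let $\lambda$ be the largest of the numbers $|a_i|^{1/(n-i)}$ in the minimal relations of the generators.

For $c\ne0$ with $|c|\ge\lambda$, use the bases $(c^{-i}\nabla^im')$ of the quotients, where $m'$ is the generator. Rescale them so that the off-diagonal blocks are negligible. The matrix $Q$ of $\nabla$ is then $c$ times an integral matrix, plus diagonal terms of the form $\partial g/g$. If $|c|=\lambda$, the integral matrix has non-nilpotent reduction.

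It therefore suffices to exclude two cases: $\lambda>\|\partial\|$, and $\lambda=\|\partial\|$ with $\partial$ straight. In both cases $|\partial g/g|<\lambda$ for all $g\neq0$. Take $|c|=\lambda$. The trace of $Q$ has the form $\partial g/g$, so the reduction of $Q/c$ is traceless and non-nilpotent. It thus has two distinct eigenvalues. After an integral change of basis, this reduction is block diagonal, with two blocks of disjoint spectra.

Consider the operator
$$\Phi(X)=\partial X+Q_{22}X-XQ_{11}.$$
It is bijective, with $|\Phi X|=\lambda|X|$. This is clear if $\|\partial\|<\lambda$. In the straight case, first replace $Q_{11}$ and $Q_{22}$ by nearby matrices over $\ker\partial$. Then $\Phi=\partial+\Psi$ with $\Psi$ commuting with $\partial$, and $\sum(-\partial)^n\Psi^{-n-1}$ is an inverse by Lemma 2.1(b). The assertion survives the perturbation.

By the contraction principle, the equation $\Phi(X)+Q_{21}-XQ_{12}X=0$ has a solution with $|X|<1$. Its graph is $\nabla$-stable. Exchanging the blocks gives a stable complement. The injectivity of the analogous operators $\Phi$ shows that no nonzero linear map between these two summands commutes with $\nabla$.

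For $D'$ in the commuting basis, $\nabla_{D'}-\alpha_\nu(D')$ commutes with $\nabla$. Its off-diagonal blocks are linear maps commuting with $\nabla$, so they vanish. This contradicts the indecomposability of $M_\nu$. ∎

*Proof of Theorem 4.1.* We use induction on $\dim\mathcal G$. For a frame $t$, put
$$\|D\|_*=\max_{l,\nu}\big(|Dt_l/t_l|,\ |\alpha_\nu(D)|\big).$$

*Case 1: $\|\partial_D\|\le\|D\|_*$ for all $D$.* Take $L=C$. By (4.1), $\|\cdot\|_*$ is a norm. It equals $\max(\|\partial_D\|,|\alpha_\nu(D)|)$, so it is $G$-invariant.

Among the closed forms $dt_l/t_l$ and $\alpha_\nu$, choose a basis of $\mathcal G^*$ whose determinant has maximal absolute value. The dual basis $(\theta_i)$ is commuting, and is orthonormal by Cramer's rule.

By Lemma 4.2(a), the $\theta_i$-stable module generated by a lattice in $M_\nu$ is finitely generated. Apply this successively to the commuting $\theta_i$. We get a lattice in $M$ that is stable under the unit ball of $\mathcal G$. Let $\Lambda$ be the sum of its finitely many $G$-conjugates.

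Let $\theta$ be as in (3). By (2.1), $|\theta g|<|g|$ for all $g\ne0$. So $\theta$ acts linearly on the reduction of $\Lambda$. The bracket of two such elements has coefficients in $C^{\circ\circ}$, so their reductions commute.

If $\|\theta\|_*=1$, then $|\alpha_\nu(\theta)|=1$ for some $\nu$. The submodule $\Lambda\cap M_\nu$ is stable and is a direct summand of $\Lambda$. The trace of $\theta$ on it has the form $(\dim M_\nu)\alpha_\nu(\theta)+\theta g/g$, which is a unit. This proves (3).

*Case 2: $\|D\|_*<\|\partial_D\|=s$ for some $D$.* By (2.1), $\partial_D$ is contracting. Consider the elements $D'$ with all $|\alpha_\nu(D')|<s$ and with $|D'f|<s|f|$ for all $f\ne0$. They form an open $G$-stable $C^\circ$-module containing $D$. Averaging over $\mu$ does not change $\partial_D$. So Lemma 3.1 lets us take $D$ invariant.

By Theorem 2.4, $C=\langle L_1,v\rangle$ with $\partial_D=\partial_v$ and $v$ invariant. Choose $g_\nu$ with $\partial_vg_\nu=\alpha_\nu(D)$. The closed forms $df$, for $f\in L_1$, and $\alpha_\nu-dg_\nu$ vanish on $D$. Together with $dv$ they span $\mathcal G^*$, by (4.1). Hence $D$ belongs to a commuting basis whose other members kill $v$. Their $L_1$-span is
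$$\mathcal G_1=\{D':[D,D']=0,\ D'v=0\}.$$

By Lemma 4.2(b), $\nabla_D$ has a matrix $Q$ with $|Q|<\|\partial_v\|$. Iterating Lemma 2.1(c) solves $\partial_vY=-QY$ with $|Y-1|<1$. So $M_1=\ker\nabla_D$ is an $L_1$-form of $M$. Apply the induction hypothesis to the linear system $(M_1,\mathcal G_1)$ over $L_1$, and append $v$ and $D$. ∎

## 5. Charts

Fix an orbifold germ $(A,K')$ with cover $R$. Let $F\subset\kappa$ be the residue fields of $A$ and $R$. Fix a nontrivial absolute value on $F$ that is trivial on $k$, and extend it to $\kappa=\overline F$. The completion $C$ of $\kappa$ is a c-field. For $f\in R$, write $\bar f$ for its residue and put $|f|=|\bar f|$. The ring $R^+=\{f\in R:|f|\le1\}$ is local and henselian.

Let $w=(t,u^{(1)},\dots,u^{(m)})$ be a tuple in $A$ whose residues form a tower of $C$, split into a frame and layers. Assume that within each layer the ratios $\rho_i/\rho_j$ lie in $\Gamma$. Let $H_l\subset R$ be the algebraic closure of $k(t,u^{(\le l)})$, and put $H=H_m$. We also regard $H$ as a dense subfield of $C$.

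Let $z$ be a tuple of Galois eigenvectors in $B$, each lying in $A$ or in $\mathfrak m$, such that $(dw,dz)$ is a basis of $\Omega_{R/k}$. We treat $z$ as a top level $u^{(m+1)}$, and we fix a monomial $r_j$ for each $z_j$.

A *polydisc* at level $l$ consists of centers $a_i\in H_{l-1}$ and monomials $c_i$ with $|u_i-a_i|<|c_i|$, subject to these conditions.

* For $l\le m$, the ratio $|c_i|/\rho_i$ is independent of $i$.
* At the top level, $c_j=cr_j$ for a single monomial $c$, and $a_j=0$ whenever $z_j\in\mathfrak m$.

Its coordinates are $y_i=(u_i-a_i)/c_i$. For a local subring $P\subset H_{l-1}^\circ$, let $P\{y\}\subset R^+$ be the henselization of $P[y]$ at $(\mathfrak m_P,y)$. These coordinate changes are a version of the Puiseux packages of [CRS, De].

**Lemma 5.1.** *The rings $H_{l-1}^\circ\{y\}$ increase as the polydisc shrinks. Their union is $H_l^\circ$ for $l\le m$, and is $R^+$ at the top level.*

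*Proof.* The first assertion is clear. Let $l\le m$ and $0\ne f\in H_{l-1}[u]$. The $\partial_i$ are contracting, so $\rho^\beta|\partial^\beta f|<|f|$ for $\beta\ne0$. By Taylor's formula, $f\in f(a)(1+H_{l-1}^{\circ\circ}[y])$ on every small polydisc. So the union is the henselization of the valuation ring of $H_{l-1}(u)$. By (O), this is $H_l^\circ$.

At the top level, $R$ is ind-étale over $H[z]$. Each $f\in R$ is therefore a rational function of $(z,s)$ with unit denominator, where $s$ is a simple root of some $P(z,\cdot)$ with coefficients in $H[z]$. Take $c'\in H$ with $|c|\ll|c'|\ll1$, and $b\in H$ with $|s-b|<|c'|$. After division by a constant, $P(a+cry,b+c'Y)$ reduces to $Y$. By Hensel's lemma, $(s-b)/c'\in H^\circ\{y\}$. Hence $f\in H^\circ\{y\}$ on small polydiscs, provided $|f|\le1$. ∎

Suppose $f$ lies in the ring of a top polydisc with radius parameter $c_0$. On any smaller polydisc, Taylor's formula gives
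$$f\in f(a)+\sum_j\frac{\partial f}{\partial z_j}(a)\,(z_j-a_j)+(c/c_0)^2H^\circ\{y\}.\tag{5.1}$$
Moreover, $f(a)\to\bar f$ as $a\to\bar z$, and likewise for the derivatives of $f$.

A *cone* is a $\mathbb Q$-basis $X=(X_i)$ of the group of monomials, with all $|X_i|<1$. We order cones by the monoids they generate. Put $S_0=\overline{k(\xi)}\{X\}$. By (P) and (O), these rings form a directed system with union $H_0^\circ$.

A *chart* is a choice of a cone and of one polydisc at each level. It defines rings
$$S_l=S_{l-1}\{y^{(l)}\},\qquad S=S_{m+1}\subset R^+.$$
The ring $S$ is regular and strictly henselian, with parameters $X$ and the $y^{(l)}$. Put $\mathfrak x=(X_1,X_2,\dots)S$, and write $S[1/X]$ for the localization inverting all $X_i$. Let $\mathcal T(S)$ be the module of derivations of $S$ that are logarithmic along the $X_i$.

A property holds for *small charts* if it holds whenever the choices are made as follows. The top polydisc is small enough. Each following polydisc, in descending order, is small enough in terms of those already chosen. Finally, the cone is large enough. Finitely many such properties can be imposed together.

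By Lemma 5.1, a given $f\in R$ has the following properties on small charts.

* It lies in $S[1/X]$.
* It lies in $S$ if $|f|\le1$, and in $\mathfrak x$ if $|f|<1$.
* If $f\in R^\times$, it is a unit of $S$ times a Laurent monomial in $X$.

For $f\in H$, no condition on the top polydisc is needed.

**Lemma 5.2.** *For small charts, $S$ is the cover of the orbifold germ $(S\cap K,K'(X))$.*

*Proof.* We first show that $K\cap\mathfrak m_S$ generates an $\mathfrak m_S$-primary ideal. It contains powers of the $X_i$, and of the coordinates $y_j$ with $z_j\in\mathfrak m$.

Let $u_i$ be any other variable, at level $l$. Let $\varphi$ be the minimal polynomial of $a_i$ over $k(t,u^{(<l)})$, so that $\varphi(u_i)\in K$. Divide $\varphi(a_i+c_iy_i)$ by a suitable monomial. The result is a polynomial in $y_i$ over $H_{l-1}^\circ$, with no constant term and at least one unit coefficient. On small charts its coefficients lie in $S_{l-1}$, and a power of it lies in $K$. The assertion follows by induction on $l$.

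Take a normal finitely generated subalgebra of $S\cap K$, with fraction field $K$, that contains these elements and $\xi$. Let $A'$ be its localization at the center of $S$. By Zariski's main theorem, $S$ is finite over $A'^{\,sh}$. In particular $A'=S\cap K$.

The field $K'(X)$ is abelian over $K$, and on small charts it lies in $\operatorname{Frac}S$. Let $S'\subset S$ be the strict henselization of the normalization of $A'$ in $K'(X)$. It is normal, and $S$ is finite over it. So $S\cap\operatorname{Frac}S'=S'$.

Clearly $S_0\subset S'$. If $S_{l-1}\subset S'$, then the coordinates at level $l$ lie in $S\cap\operatorname{Frac}S'$, so $S_l\subset S'$. Thus $S'=S$. ∎

Put $\vartheta=\prod\rho_i/|u_i|$, the product running over all variables of levels $1,\dots,m$.

**Lemma 5.3.** *(a) Let $h$ be a monomial with $|h|<\vartheta$. On small charts, every derivation $\eta$ with all $\eta w_i/w_i$ and all $\eta y^{(m+1)}_j$ in $hS$ belongs to $\mathfrak x\mathcal T(S)$.*

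*(b) Suppose that the first $l$ layers are affine. A given derivation of $H_l$ of norm at most $1$ lies in $\mathcal T(S_l)$ on small charts.*

*Proof.* (a) On small charts each $w_i$ is a unit times a monomial. So the matrix expressing $(dw/w,dy^{(m+1)})$ in terms of $(d\xi,dX/X,dy)$ has entries in $S$. It is block triangular, and its determinant is a unit times $\prod c_i/u_i$. This determinant has absolute value at least $\vartheta$. For a large cone, the quotient of $h$ by the determinant lies in $\mathfrak x$. Now apply Cramer's rule.

(b) The proof of (a) applies to $S_l$ and does not use that $w$ lies in $A$. Translating each $u_i$ by an element of the preceding field $H_{j}$ brings $\vartheta$ arbitrarily close to $1$, without changing the charts. This proves (b) for derivations of norm less than $1$.

For the general case we use induction on $l$; the case $l=0$ is clear. By affineness and density, we may assume that $\eta$ preserves $H_{l-1}$ and that $\eta u=Qu+b$ over $H_{l-1}$. We have $Q_{ij}=\partial_j\eta(u_i-a_i)$ for every $a_i\in H_{l-1}$. Hence $|Q_{ij}|\le\rho_i/\rho_j$. On any polydisc,
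$$\eta y_i=\sum_jQ_{ij}\frac{c_j}{c_i}\,y_j-\frac{\eta c_i}{c_i}\,y_i+\beta_i,\qquad\beta_i\in H_{l-1}.$$
The linear coefficients have absolute value at most $1$. So does $\beta_i$, because $|\eta y_i|\le|y_i|<1$. On small charts all these coefficients lie in $S_{l-1}$. The induction hypothesis applies to $\eta|_{H_{l-1}}$. ∎

## 6. The inductive step

**Proposition 6.1.** *In the setting of §5, suppose that $\mathcal F$ is elementary on $(A,K')$ with boundary $\pi_1,\dots,\pi_p$. Fix finitely many elements of $R^+$ and of $R^\times$. There is an orbifold germ with boundary on which $\mathcal F$ is elementary, whose cover $S$ is dominated by $R^+$. It can be chosen so that $S$ contains the given elements of $R^+$, and so that the $\pi_i$ and the given elements of $R^\times$ are units times Laurent monomials in the new boundary.*

*Proof.* Let $G\subset\operatorname{Aut}(R/A)$ be the stabilizer of the absolute value. Then $C^G=\widehat F$. The kernel $\mu$ of the action on $C$ is the inertia group, which is central in $G$ and embeds in $\operatorname{Gal}(K'/K)$.

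**Step 1: the normal linear system.** Put $\Omega=\Omega_{R/k}\otimes_RC$, so that $T(C)\subset\Omega^*$. Define
$$N=T(C)^\perp\subset\Omega,\qquad M=\{\omega\in N:\omega(\mathcal E)=0\}.$$
Let $\mathcal G\subset\mathcal E\otimes_RC$ be the preimage of $T(C)$. For $D=\sum g_i\partial_i\in\mathcal G$ and $\omega=\sum h_j\,df_j\in M$, put
$$D\omega=\sum_j(Dh_j)\,df_j+\sum_{i,j}g_ih_j\,d(\partial_if_j).\tag{6.1}$$

To see that this defines a linear system, choose any $w\subset A$ lifting a tower, and complete it to a differential basis $(w,z)$ of $R$. The completion of $R\otimes_HC$ along the kernel of its map to $C$ is
$$\mathcal P=C[[Z]],\qquad Z_j=z_j-\bar z_j.$$
Let $I=(Z)$. Each derivation of $R$ extends uniquely to a derivation of $\mathcal P$ in $\mathcal P\cdot T(C)+\sum\mathcal P\,\partial/\partial Z_j$. Also $I/I^2=N$.

Let $\mathcal E'$ be the Lie algebra of elements of $\mathcal E_{\mathcal P}=\mathcal E\otimes_R\mathcal P$ that preserve $I$. It acts on $C$ and on $N$. It preserves
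$$M=\{\phi\in I:\mathcal E\phi\subset I\}/I^2,$$
because $\delta D\phi=D\delta\phi+[\delta,D]\phi$ for $\delta\in\mathcal E$. The submodule $I\mathcal E_{\mathcal P}$ acts trivially on $C$ and $M$. So $\mathcal G=\mathcal E'/I\mathcal E_{\mathcal P}$ acts by operators closed under commutators. The action is the Lie derivative (6.1), which is independent of $(w,z)$ and is $G$-equivariant.

It remains to check non-nilpotence. Let $\mathfrak k$ be the kernel of $\mathcal E\otimes\kappa\to\operatorname{Der}(R,\kappa)$. Let $W\subset\Omega_{R/k}\otimes\kappa$ be the annihilator of $\mathcal E$. Then $\mathfrak k$ acts on $W$ by $df\mapsto d(\partial f)$, with image in $\mathfrak m/\mathfrak m^2$.

Choose $\delta_j\in\mathcal E$ spanning a complement of $\mathfrak k$, and $f_j\in R$, with $\delta_if_j=\delta_{ij}$. A nonzero class in $\mathfrak k$ has a lift $\partial-\sum(\partial f_j)\delta_j$ that kills all $f_j$. The linear part of this lift is non-nilpotent, since $\mathcal F$ is elementary. So the class acts non-nilpotently on $W$.

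As $\kappa$ is algebraically closed, this remains true after extending scalars to $C$. The image of the action lies in $W_C\cap N=M$, so the action on $M$ is non-nilpotent too.

**Step 2: coordinates.** Apply Theorem 4.1, and then apply Proposition 3.2 to $L$. We get an invariant tower $w^0=(t,u,v)$ of $C$, in which $u$ is a sequence of affine layers. We regard each $v_j$ as a layer by itself. Fix the absolute value of a monomial $h$ with $|h|<\vartheta$.

The lines $C\,d\pi_i\subset M$ are stable under $G$ and $\mathcal G$. By Theorem 4.1(1), they are defined over $L$. Replace $\Lambda$ by
$$\Lambda+c_0^{-1}\sum_i(\Lambda\cap C\,d\pi_i),$$
with $c_0\in L^\times$ small. The intersections of the new lattice with these lines span a direct summand. The conclusions of Theorem 4.1 still hold, since the proof of (3) applies to any stable lattice.

Decompose $\Lambda$ under $\mu$. Extend each character of $\mu$ to $\operatorname{Gal}(K'/K)$, extending the trivial character trivially. Twist by these characters and apply Lemma 3.1; on $C\,d\pi_i$, use the character of $\pi_i$. We obtain a basis $(m_j/r_j)_{j\in J}$ of $\Lambda$, where the $r_j$ are monomials, the $m_j$ are $G$-eigenvectors, and $m_i\in\widehat F\,d\pi_i$ for $i\le p$. In the same way, complete $(m_j)_{j\in J}$ to an eigenbasis of $N$ by vectors $(m_j)_{j\in J'}$. Put $r_j=1$ for $j\in J'$.

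Choose $w\subset A$ with residues very close to $w^0$. By Lemma 3.3, $w=\tau w^0$ has the same layer structure and the same $\vartheta$. From now on $t,u,v$ and the monomials refer to $w$. This changes the derivations and their matrices by arbitrarily small amounts.

For $f\in R$, let $Z(f)\in N$ be the class of $f-\bar f$. We claim that each $m_j$ is a limit of vectors $Z(z_j)$, where $z_j\in B$ is an eigenvector lying in $A$ or in $\mathfrak m$. For $j\le p$, take $z_j\in A^\times\pi_j$.

For the other indices, let $\psi$ be the character of $m_j$, and put $N_1=(\mathfrak m/\mathfrak m^2)\otimes C$. The extension $B^\mu/A$ is étale, so each of its Galois eigenspaces contains a unit. It follows that $B^\psi\cap\mathfrak m$ spans the $\psi|_\mu$-part of $\mathfrak m/\mathfrak m^2$. So $Z(B^\psi\cap\mathfrak m)$ is dense in $N_1^\psi$. If $\psi\ne1$, this proves the claim, because $\mu$ acts trivially on $N/N_1$.

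If $\psi=1$, we may work modulo $N_1$, that is, in $\Omega_{F/k(w)}\otimes C$. The space $N^G$ is the $\widehat F$-span of $Z(A)$, and $H^G$ is dense in $\widehat F$. So it suffices to find, for each $g\in H^G$, elements $g_n\in F$ with $g_n\to g$ and $dg_n\to0$.

Let $\Phi$ be the Newton map of the minimal polynomial of $g$ over $F$. Start with $g_0\in F$ close to $g$, and put $g_{n+1}=\Phi(g_n)$. Then
$$dg_{n+1}=(d\Phi)(g_n)+\Phi'(g_n)\,dg_n,$$
where $d\Phi$ denotes differentiation of the coefficients. Here $\Phi'(g_n)\to0$ and $(d\Phi)(g_n)\to dg=0$. So $dg_n\to0$, and the claim follows.

**Step 3: generators on a thin polydisc.** Let $H'\subset H$ be the algebraic closure of $k(t,u)$. Choose derivations $\theta_i'$ of $H'$, of norm at most $1$, close to $\tau\theta_i\tau^{-1}$. Choose matrices $Q_i$ over $H'^\circ$ close to the matrices of the $\theta_i$ on $\Lambda$.

Let $y_j=(z_j-a_j)/(cr_j)$ be the coordinates of a top polydisc. In the coordinates $(w,y)$, consider the model fields
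$$v_j\frac{\partial}{\partial v_j},\qquad\frac{\partial}{\partial y_j}\ \ (j\in J'),\qquad
\Theta_i=\theta_i'+\sum_{j,l\in J}(Q_i)_{jl}\,y_l\frac{\partial}{\partial y_j}-\frac{\theta_i'c}{c}\sum_jy_j\frac{\partial}{\partial y_j}.\tag{6.2}$$

*Claim. The choices can be made, with an arbitrarily small top polydisc, so that $\mathcal E$ has a basis differing from (6.2) by derivations $\eta$ with all $\eta w_i/w_i$ and $\eta y_j$ in $hH^\circ\{y\}$. Relative to a basis of $\mathcal E$ fixed in advance, its matrix has entries in $H[z]$ and determinant in $H^\times$.*

The image of $\mathcal E\otimes C$ and $T(C)$ together span $M^\perp$. So there are $\delta_j\in\mathcal E\otimes C$, for $j\in J'$, with $m_l(\delta_j)=\delta_{lj}$ for all $l$. Together with $\mathcal G$ they span $\mathcal E\otimes C$.

Fix $w$ close enough to $w^0$. Using the fixed basis of $\mathcal E$, lift the $\delta_j$ and the basis $(v_jD_j,\theta_i)$ of $\mathcal G$ to $\mathcal E_{\mathcal P}$ with constant coefficients. From each lifted basis element $D$ of $\mathcal G$, subtract a combination of the $\delta_j$ with coefficients in $I$, so that $D$ kills $m_j\in I/I^2$ for all $j\in J'$. This does not change its action on $C$ or $M$.

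Now choose $z$ with $Z_j$ close enough to $m_j$ in $N$. The coefficients in $I$ just used may be taken to be linear forms in $Z$. In $\mathcal P$, we then have:

* $\delta_j(Z_l/r_l)$ has constant term close to $\delta_{jl}$;
* $Dw_i/w_i$ has constant term close to the corresponding value for the model field;
* $D(Z_j/r_j)$ has no constant term. Its linear part is close to $\sum_l(Q_i)_{jl}Z_l/r_l$ if $D$ lifts $\theta_i$ and $j\in J$, and is close to zero otherwise.

In these fields, replace $Z_j$ by $z_j-a_j$, and replace the coefficients in $C$ by nearby elements of $H$. This gives a basis of $\mathcal E$ whose matrix has the stated form.

The values of this basis on $w_i$ and on $(z_j-a_j)/r_j$ are $H$-linear combinations of finitely many fixed elements of $R$. The coefficients converge as the approximations improve, since $\partial a_j/\partial w_i\to\partial\bar z_j/\partial w_i$. By (5.1), each value is the sum of a constant term, a linear term, and an element of $c^2c_1H^\circ\{y\}$, where $c_1$ is fixed. The constant and linear terms converge to those computed in $\mathcal P$.

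Choose $c$ small, and then choose $a$ and the coefficients close enough to their limits. Multiply the fields coming from the $\delta_j$ by $c$. Since $dc/c$ is a $\mathbb Q$-linear combination of the $dx_i/x_i$, the claim follows.

**Step 4: non-nilpotence.** Complete the top polydisc to a small chart $S$. Let $v'_j$ be the chart coordinate attached to $v_j$. Replace the fields $v_j\partial/\partial v_j$ by the $\partial/\partial v'_j$. In $\Theta_i$, replace $\theta_i'$ by its extension that kills the $v'_j$.

By Lemma 5.3(b), the new model fields lie in $\mathcal T(S)$. Each $v_j$ is a unit times a monomial. So this change of basis has entries in $S$, and its determinant is a unit times a monomial. Apply the same change to the basis from Step 3, and call the result $(E_i)$. By Lemma 5.3(a), the $E_i$ are congruent to the model fields modulo $\mathfrak x\mathcal T(S)$.

Modulo $\mathfrak x$, the entries of $Q_i$ and the elements $\theta_i't_l/t_l$ are constants in $\overline{k(\xi)}$. They are the reductions that occur in Theorem 4.1(3).

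Let $E$ be an $S$-combination of the $E_i$ with at least one unit coefficient. If the coefficient of some $\partial/\partial v'_j$, or of some $\partial/\partial y_j$ with $j\in J'$, is a unit, then $E$ is nonsingular. Otherwise, let $\theta$ be the corresponding nonzero residual combination of the $\theta_i$. There are three possibilities.

* If some $\theta\xi_l$ has nonzero residue, then $E$ is nonsingular.
* If $E$ is singular and some $\theta x_l/x_l$ has nonzero residue, then some $X_l$ is an eigenvector of the linear part of $E$ with nonzero eigenvalue.
* Otherwise $\theta c/c$ has zero residue. Modulo $\mathfrak x+\mathfrak m_S^2$, the field $E$ acts on the span of $(y_j)_{j\in J}$ by the reduced matrix of $\theta$. This matrix is non-nilpotent by Theorem 4.1(3).

So $E$ is nonsingular or has non-nilpotent linear part.

**Step 5: saturation.** Take as new boundary the $X_i$ together with $y_1,\dots,y_p$. It remains to show that the $E_i$ generate all logarithmic derivations of $S$ tangent to $\mathcal F$.

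There is a smooth finitely generated subalgebra $R_0\subset R$, with étale coordinates $(w,z)$, on which the fixed basis of $\mathcal E$ generates a saturated module of logarithmic derivations. It can be chosen before the top polydisc. So we may assume $R_0\subset S[1/X]$. This inclusion is flat, since $(dw,dz)$ is a differential basis of both rings. By Steps 3 and 4, the $E_i$ are logarithmic and generate a saturated module over $S[1/X]$. In particular, for $j\le p$,
$$E_iy_j\in S\cap y_jS[1/X]=y_jS.$$

It now suffices to prove that the $E_i$ are independent in $\mathcal T(S)\otimes\operatorname{Frac}(S/\mathfrak x)$, for then no $X_l$ divides all their maximal minors. Consider a relation among the model fields. Evaluating on $dv'_j$ removes the fields $\partial/\partial v'_j$. Evaluating on $dt_l/t_l$ shows that the coefficient vector $g$ of the $\Theta_i$ lies in the span of the residual combinations in Theorem 4.1(3).

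These combinations act by commuting matrices, and none of the nonzero ones is nilpotent. So their weights $\chi$ have no common nonzero kernel vector. Evaluating on a common eigenvector of weight $\chi$ in the span of $(y_j)_{j\in J}$ gives $\chi(g)=0$. Hence $g=0$, and the relation is trivial.

Thus $\mathcal F$ is elementary on the orbifold germ given by Lemma 5.2. The assertions about functions hold on small charts, since $z_i=cr_iy_i$ and $z_i\in A^\times\pi_i$ for $i\le p$. ∎

**Proof of Theorem A.** The valuation has finite rank. Let
$$K=O_0\supsetneq O_1\supsetneq\dots\supsetneq O_d=O$$
be all the valuation rings containing $O$. We prove the theorem for $O_j$ by induction on $j$. For $O_0$, take $A=K'=K$. Then $\mathfrak m=0$, and every nonzero derivation is nonsingular.

Suppose that a germ $(A,K')$ works for $O_j$. The ring $O_{j+1}$ induces an absolute value on the residue field of $O_j$, and hence on the residue field $F$ of $A$. If this absolute value is trivial on $F$, the same germ works for $O_{j+1}$.

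Otherwise, apply Proposition 6.1 to the elements $f_i\in R^+$ and to the units in their monomial expressions. Since $R^+\cap K=A\cap O_{j+1}$, the ring $O_{j+1}$ dominates the new germ. ∎

## 7. Log canonicity

Recall that $\mathcal F$ is log canonical if $a(\nu,\mathcal F)\ge-\epsilon(\nu)$ for all divisorial valuations $\nu$. Here $\epsilon(\nu)$ is $0$ for invariant divisors and $1$ otherwise [CS, §3].

In rank one, the next proposition is due to McQuillan–Panazzolo [MP]. For local criteria in higher rank, see also [LC]. We include a proof for completeness.

**Proposition 7.1.** *If $\mathcal F$ is elementary on $(A,K')$ and $A$ has residue field $k$, then $\mathcal F$ is log canonical on $\operatorname{Spec}A$.*

*Proof.* Let $\nu$ be a divisorial valuation that is nonnegative on $A$. It defines a norm on derivations as in §2, whose unit ball consists of the logarithmic fields. The required inequality says that a local generator of a Cartier power of $\det T_{\mathcal F}$ has norm at least $1$.

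Let $B_0$ be the local ring of $B$ under $R$. Extend $\nu$ to $K'$ so that it is nonnegative on $B_0$; this does not change norms. Take a basis $(E_i)$ of $\mathcal E$ defined over $B_0$. Checking in codimension one, the corresponding power of $\bigwedge E_i$ is a regular multiple of the generator above. So it suffices to prove $\|\bigwedge E_i\|\ge1$.

If this fails, the theory of elementary divisors gives $D=\sum g_iE_i$ with $\min\nu(g_i)=0$ and $\|D\|<1$. By the regular base change $B_0\to\widehat R$, extend $\nu$ to $\operatorname{Frac}\widehat R$, keeping $\|D\|<1$. Compose $\nu$ with a valuation of its residue field to obtain a valuation $\nu'$ dominating $\widehat R$. Rescale $D$ by a $\nu$-unit so that $\min\nu'(g_i)=0$. We obtain a contradiction by finding $f\ne0$ with $\nu'(Df)\le\nu'(f)$.

By the formal Frobenius theorem, we may write $\widehat R=k[[y,z]]$ and take a basis consisting of the $\partial/\partial y_j$ and of singular fields $E_i$ on $k[[z]]$. If the coefficient in $D$ of some $\partial/\partial y_j$ is a $\nu'$-unit, take $f=y_j$.

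Otherwise, use (L): the linear parts of the $E_i$ commute, and their weights separate them. Choose a weight $\chi$ with $\nu'(\sum g_i\chi(E_i))=0$. Choose a $k$-combination $E$ of the $E_i$ that separates all their weights on $\operatorname{gr}k[[z]]$. This is possible because $k$ has infinite degree over every finitely generated subfield.

Let $E_s$ be the semisimple part of $E$. The operator $\operatorname{ad}E_s$ preserves $\sum k[[z]]E_i$ and acts trivially on its fiber. So we may assume that the $E_i$ commute with $E_s$.

Let $W\neq0$ be the $\chi(E)$-eigenspace of $E_s$, and let $\mathfrak a$ be the ideal it generates. The operators $N_i=E_i-\chi(E_i)$ preserve $W$. On each graded piece of $W$ they are commuting and nilpotent. By the Artin–Rees lemma, all sufficiently long words in the $N_i$ map $W$ into $(z)\mathfrak a$.

Take an element of $W$ of minimal $\nu'$-value, and apply a longest word that keeps this value. The result $f$ satisfies $\nu'(N_if)>\nu'(f)$ for all $i$. Hence $\nu'(Df)=\nu'(f)$. ∎

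**Proof of Corollary B.** Compose $O$ with a valuation of its residue field, so that the residue field becomes $k$. This is harmless, since the conclusions pass to localizations. Apply Theorem A, taking for the $f_i$ generators of the coordinate ring of an affine neighborhood of the center on $X$. The resulting ring $A$ is the local ring at the center on a normal projective model $Y$ dominating $X$. Now apply Proposition 7.1. ∎

## References

[ABTW] D. Abramovich, A. Belotto da Silva, M. Temkin, J. Włodarczyk, *Principalization on logarithmically foliated orbifolds*, arXiv:2503.00926.

[AK] D. Abramovich, K. Karu, *Weak semistable reduction in characteristic 0*, Invent. Math. 139 (2000).

[Be] A. Belotto da Silva, *Local monomialization of a system of first integrals of Darboux type*, Rev. Mat. Iberoam. 34 (2018).

[Ca] F. Cano, *Reduction of the singularities of codimension one singular foliations in dimension three*, Ann. of Math. 160 (2004).

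[CF] F. Cano, M. Fernández-Duque, *Truncated local uniformization of formal integrable differential forms*, arXiv:1808.09067.

[CRS] F. Cano, C. Roche, M. Spivakovsky, *Reduction of singularities of three-dimensional line foliations*, RACSAM 108 (2014).

[CS] P. Cascini, C. Spicer, *Recent progress on the Minimal Model Program for foliations*, arXiv:2604.09027.

[Cu] S. D. Cutkosky, *Local monomialization and factorization of morphisms*, Astérisque 260 (1999).

[De] J. Decaup, *Simultaneous monomialization*, arXiv preprint (2019).

[FD] M. Fernández-Duque, *Local uniformization of codimension one foliations*, arXiv:1611.08730.

[Ke] K. S. Kedlaya, *Good formal structures for flat meromorphic connections*, I, Duke Math. J. 154 (2010); II, J. Amer. Math. Soc. 24 (2011).

[LC] *On log canonical locally free foliations: local characterisation and relative resolution*, arXiv:2612.13506.

[MP] M. McQuillan, D. Panazzolo, *Almost étale resolution of foliations*, J. Differential Geom. 95 (2013).

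[Pa] D. Panazzolo, *Resolution of singularities of real-analytic vector fields in dimension three*, Acta Math. 197 (2006).

[Se] A. Seidenberg, *Reduction of singularities of the differential equation $A\,dy=B\,dx$*, Amer. J. Math. 90 (1968).

[Te] M. Temkin, *Inseparable local uniformization*, J. Algebra 373 (2013).

[Za] O. Zariski, *Local uniformization on algebraic varieties*, Ann. of Math. 41 (1940).
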